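\documentclass[11pt]{amsart}
\usepackage[margin=1.35in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb}
\usepackage{microtype}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=black,citecolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks[1]

\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Rm}{\mathcal R}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\title[Stable hypersurfaces beyond the Bernstein range]
{Stable hypersurfaces beyond the Bernstein range\\
and do Carmo's problem in $\R^{18}$}
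\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a stable intrinsic ball of radius $R$ in a two-sided immersed
hypersurface of constant mean curvature in $\R^{n+1}$, $n\leq16$, has first
Dirichlet eigenvalue at most $C/R^2$. No area or curvature bound is assumed, and
the ambient space may be any manifold with nonnegative curvature operator. The
proof is an $L^1$ estimate for a Green spinor. It also answers do Carmo's
question in $\R^{n+1}$ for every $n\leq17$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:introduction}

A basic problem on stable hypersurfaces is to decide which a priori estimates
follow from stability alone, with no assumption on the area.
Let $F:(M^n,g)\to N^{n+1}$ be a smooth immersion of a connected manifold, with
global unit normal $\nu$, second fundamental form $A$, and constant mean curvature
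$H=\tr A$. Put $W:=|A|^2+\Ric_N(\nu,\nu)$. An open set $\Omega\subset M$ is
\emph{stable} if
\begin{equation}\label{eq:stability}
 \int_M Wf^2\leq\int_M|\nabla f|^2,\qquad f\in C_c^\infty(\Omega).
\end{equation}
The \emph{index} of $M$ is the supremum of the dimensions of the subspaces of
$C_c^\infty(M)$ on which $\int(|\nabla f|^2-Wf^2)$ is negative definite.

For minimal hypersurfaces in $\R^{n+1}$ with $n\leq6$, the problem is settled by
the stable Bernstein theorem. It is due to do Carmo--Peng~\cite{dCP},
Fischer-Colbrie--Schoen~\cite{FCS} and Pogorelov~\cite{Pog} for $n=2$, to
Chodosh--Li~\cite{CL} for $n=3$, to Chodosh--Li--Minter--Stryker~\cite{CLMS} for
$n=4$, to Mazet~\cite{Maz} for $n=5$, and to Hong--Li--Wang~\cite{HLW} for $n=6$.
It is equivalent to a pointwise curvature estimate. For $n\geq7$ both statements
are false, as the examples of Hardt--Simon~\cite{HS} show, and the integral
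estimates of Schoen--Simon--Yau~\cite{SSY} need a volume bound to be effective.

A test case that makes sense in every dimension is the question of
do Carmo~\cite{dC}: must a complete noncompact hypersurface of constant mean
curvature and finite index in $\R^{n+1}$ be minimal? The answer is yes for $n=2$
by da Silveira~\cite{Sil} and L\'opez--Ros~\cite{LR}, for $n=3,4$ by
Cheng~\cite{ChX} and Elbert--Nelli--Rosenberg~\cite{ENR}, for $n=5$ by
Chen--Hong--Li~\cite{CHL}, and for $n=6$ by Wang~\cite{Wang}.
Miranda~\cite{Mir} treated six-dimensional ambient products. These results stay
within the range of the Bernstein theorem. In higher dimensions the answer is known
under growth assumptions~\cite{AdC,dCZ,INS}, and Niu~\cite{Niu} recently settled
the properly embedded case. What has to be excluded is a hypersurface that spreads
out like hyperbolic space.

We exclude this behavior, locally and quantitatively, up to dimension sixteen.
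Write $B_R(p)$ for an intrinsic ball of $M$, and let $\lambda_1(\Omega)$ be the
infimum of $\int|\nabla f|^2/\int f^2$ over nonzero $f\in C_c^\infty(\Omega)$.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ with the following property. Let
$2\leq n\leq16$ and $\kappa\geq0$, and suppose that the curvature operator of
$N^{n+1}$ is at least $-\kappa$. Let $F:M^n\to N$ be a two-sided immersion of
constant mean curvature. If $B_R(p)$ is stable and has compact closure in $M$, then
\begin{equation}\label{eq:main}
 \lambda_1(B_R(p))\leq C\bigl(R^{-2}+\kappa\bigr).
\end{equation}
\end{theorem}

This has the form of Cheng's estimate~\cite{ChS} for manifolds with a lower Ricci
bound, although the Ricci curvature of $M$ is not controlled. In a Euclidean space
it is the estimate that Euclidean volume growth would give. For minimal
hypersurfaces it has the following consequences.

\begin{corollary}\label{cor:minimal}
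Let $M^n\to\R^{n+1}$, $2\leq n\leq16$, be a two-sided minimal immersion, and let
$B_R(p)$ be stable with compact closure. Then, for a universal constant $C$:
\begin{enumerate}
\item $B_R(p)$ contains a nonempty smooth domain $\Omega$ with
$|\partial\Omega|\leq C|\Omega|/R$;
\item $\inf_{B_R(p)}|A|\leq C/R$;
\item the orthogonal projection of $F(B_R(p))$ to any two-plane has diameter at
least $R/C$.
\end{enumerate}
\end{corollary}

When $W$ has a positive lower bound, \eqref{eq:main} bounds the radius.

\begin{corollary}[Radius and diameter estimates]\label{cor:radius}
Let $2\leq n\leq16$, let $N^{n+1}$ have nonnegative curvature operator, and let
$M^n\to N$ be a two-sided immersion of constant mean curvature with
$\Lambda:=H^2/n+\inf\Ric_N>0$. Then every stable ball with compact closure has
radius at most $C\Lambda^{-1/2}$. If $M$ is complete and has finite index $I$, then
$M$ is compact and
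\[
 \diam M\leq C(I+1)\Lambda^{-1/2}.
\]
If the curvature operator is only bounded below by $-\kappa$, the same conclusions
hold with $\Lambda:=H^2$, provided that $H\neq0$ and $H^2\geq C\kappa$. Here $C$ is
universal.
\end{corollary}

For example, a complete two-sided minimal hypersurface of finite index in
$\mathbb S^{n+1}$, $n\leq16$, is compact, and its diameter is bounded linearly by
its index. For do Carmo's question we can include one more dimension.

\begin{theorem}\label{thm:docarmo}
Let $2\leq n\leq17$. Every complete noncompact two-sided hypersurface of constant
mean curvature and finite index immersed in $\R^{n+1}$ is minimal.
\end{theorem}

A hypersurface that is stable under volume-preserving variations has index at most
one. Combining our results with the compact case~\cite{BdC,BdCE} therefore
classifies the complete two-sided ones. They are round spheres in $\R^{n+1}$ when
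$H\neq0$ and $n\leq17$, and geodesic spheres in $\mathbb S^{n+1}$ when $n\leq16$.

Theorem~\ref{thm:main} does not bound the volume of $B_R(p)$, and it does not give
a new proof of the Bernstein theorem. We do not know whether our dimension ranges
are optimal.

\subsection{Outline of the proof}

As in~\cite{HLW}, we improve the integrability of a Green kernel by testing the
stability inequality, and we compare the result with a conserved flux. Our kernel
belongs to a Dirac operator $D$ instead of the Laplacian. The hypersurface carries
a section $\one$ of unit length with $D\one=\frac H2\one$. Suppose that
$\lambda_1$ is too large, and solve
\[
 \Bigl(D-\frac H2\Bigr)\Psi=\varphi^2\one
\]
for a compactly supported function $\varphi$. We call $\Psi$ a Green spinor.

\smallskip
\noindent\textbf{Part I: Integrability of the Green spinor.}
We show that $\Psi$ belongs to $L^1$, with an exponential weight.

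\smallskip
\noindent\emph{Step 1: The exponent one.}
In the Lichnerowicz formula for $|\Psi|^{-1/2}\Psi$, whose length is
$v=|\Psi|^{1/2}$, the refined Kato inequality leaves the quadratic form
\[
 \frac4{n-1}\int|\nabla v|^2-\frac14\int Wv^2 .
\]
By stability this controls $\int|\nabla v|^2$ as soon as $n<17$. The eigenvalue
then controls $\int v^2=\int|\Psi|$.

\smallskip
\noindent\emph{Step 2: Localization.}
To work in a ball, we add an imaginary potential that is large near the boundary.
It produces a cross term of the wrong sign, which we remove with a divergence
identity for the spinor current. We take $\varphi$ to be almost a first
eigenfunction of a smaller ball, so that no local geometry enters the constants.

\smallskip
\noindent\textbf{Part II: The flux.}
The flux of $\Psi$ against $\one$ through any hypersurface enclosing the source is
$\int\varphi^2$. Thus the $L^1$ mass of $\Psi$ cannot decay, contrary to Part~I.

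\smallskip
Several ingredients are known. The hypersurface Dirac operator appears in
Witten~\cite{Wit} and B\"ar~\cite{Bar}. The refined Kato inequality goes back to
Hijazi~\cite{Hij}; see also~\cite{CGH}. The curvature bound in
Lemma~\ref{lem:dirac} follows Goette--Semmelmann~\cite{GS}. The potential is of
Callias type, with the profile used by Cecchini--Zeidler~\cite{CZ}. Spinors were
combined with spectral scalar curvature bounds by Davaux~\cite{Dav} and
Hirsch--Kazaras--Khuri--Zhang~\cite{HKKZ}. Testing stability with powers of a norm
is the method of~\cite{SSY}. In~\cite{CZ,Dav,HKKZ} the spinor is supplied by index
theory and estimated in $L^2$. The new point here is that an $L^1$ estimate lets a
flux take the place of the index, so that no topological hypothesis is needed.

\vskip.3cm

\emph{The sections are arranged as follows.}
Section~\ref{sec:preliminaries} contains the reduction to a normalized ball and the
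Dirac operator. Section~\ref{sec:inequality} proves the basic integral inequality,
and Section~\ref{sec:green} applies it to the Green spinor.
Section~\ref{sec:flux} proves Theorem~\ref{thm:main} and its corollaries.
Section~\ref{sec:critical} treats the critical dimension $n=17$.

\subsection{On the usage of AI}
This paper was written by an AI system. No step relies on numerical computation or
formal verification.

\section{Preliminaries}\label{sec:preliminaries}

Integrals are taken with respect to the induced volume. The letter $C$ denotes a
positive constant that may change from line to line. Integral inequalities for
compactly supported smooth functions or sections extend to Lipschitz ones, and we
use this without comment.

\subsection{Geometric reduction}
Call $\Omega$ \emph{$\delta$-stable} if \eqref{eq:stability} holds with $\delta W$
in place of $W$. Theorem~\ref{thm:main} is the case $\delta=1$ of the following
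statement, which holds in all dimensions.

\begin{theorem}\label{thm:delta}
Let $n\geq2$ and $\delta>\frac1{16}\max\{n-1,5\}$. Let $N$, $\kappa$ and $F$ be as
in Theorem~\ref{thm:main}. If $B_R(p)$ is $\delta$-stable and has compact closure,
then \eqref{eq:main} holds with $C=C(n,\delta)$.
\end{theorem}

If $n<6$, consider $M\times\R^{6-n}\to N\times\R^{6-n}$. The curvature operator of
the product is still at least $-\kappa$. The ball of radius $R$ about $(p,0)$ lies
in $B_R(p)\times\R^{6-n}$. Integration over the slices shows that it is
$\delta$-stable and that its first eigenvalue is at least $\lambda_1(B_R(p))$.
\emph{We may therefore assume from now on that $n\geq6$.}

\begin{lemma}\label{lem:reduction}
Let $\varepsilon,L>0$, and suppose that
$\lambda_1(B_R(p))>\max\{16L^2R^{-2},\kappa/\varepsilon\}$. After rescaling the
ambient metric, we have $\kappa\leq\varepsilon$, and there are a radius
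$r\in(L,R]$ and a function $\varphi\in C_c^\infty(B_{r-L}(p))$ such that
\begin{equation}\label{eq:normalization}
 \lambda_1(B_r(p))=1,\qquad \int\varphi^2=1,\qquad \int|\nabla\varphi|^2\leq5.
\end{equation}
\end{lemma}
\begin{proof}
The function $\lambda(r):=\lambda_1(B_r(p))$ is finite and nonincreasing. Put
$r_0:=R$ and $r_{k+1}:=r_k-L\lambda(r_k)^{-1/2}$. As long as
$\lambda(r_{j+1})>4\lambda(r_j)$ for all $j<k$, we have
\[
 r_{k+1}>R-2L\lambda(R)^{-1/2}>R/2,\qquad
 4^k\lambda(R)\leq\lambda(r_k)\leq\lambda(R/2).
\]
Hence there is a first $k$ with $\lambda(r_{k+1})\leq4\lambda(r_k)$. Rescale so
that $\lambda(r_k)=1$, and take $r:=r_k$. Then $r_{k+1}=r-L>0$ and
$\lambda(r-L)\leq4$, which gives $\varphi$. The new curvature bound is at most
$\kappa/\lambda(R)<\varepsilon$.
\end{proof}

\subsection{The Dirac operator}
Let $E$ be the pullback to $M$ of the complexified Clifford algebra bundle of $N$,
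with the convention $X\cdot X=-|X|^2$. Monomials in an orthonormal frame form a
unitary basis, and $\langle\cdot,\cdot\rangle$ denotes the real part of the
Hermitian product. Let $\bar\nabla$ be the ambient connection and $\one$ the unit
of the algebra. Our sign convention is $\bar\nabla_X\nu=-AX$.

For $X$ tangent to $M$, let $c(X)$ be left multiplication by $X\cdot\nu$. It is
skew-adjoint, and $c(X)c(Y)$ is left multiplication by $X\cdot Y$. With
$e_1,\dots,e_n$ an orthonormal frame of $M$, define
\[
 \nabla_X:=\bar\nabla_X-\frac12c(AX),\qquad D:=\sum_{j=1}^nc(e_j)\nabla_{e_j}.
\]
No spin structure is required. We refer to sections of $E$ as spinors.

\begin{lemma}\label{lem:dirac}
The connection $\nabla$ is metric and $c$ is parallel, so $D$ is a formally
self-adjoint Dirac operator. We have $D\one=\frac H2\one$. Every compactly
supported spinor $\Phi$ satisfies
\begin{equation}\label{eq:lichnerowicz}
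 \int|D\Phi|^2\geq\int|\nabla\Phi|^2
 +\int\Bigl(\frac{H^2-W}4-\frac{n^2\kappa}2\Bigr)|\Phi|^2 .
\end{equation}
\end{lemma}
\begin{proof}
Put $e_{n+1}:=\nu$. In this frame $\bar\nabla\Phi=d\Phi+\theta\Phi-\Phi\theta$,
where
\[
 \theta(X)=\frac14\sum_{a,b=1}^{n+1}\langle\bar\nabla_Xe_a,e_b\rangle e_ae_b
 =\theta^M(X)+\frac12(AX)\cdot\nu,
\]
and $\theta^M$ is the part of the sum with $a,b\leq n$. Therefore
\begin{equation}\label{eq:connection}
 \nabla\Phi=d\Phi+\theta^M\Phi-\Phi\theta .
\end{equation}
This connection is metric. It makes $c$ parallel because $\theta^M$ is the
intrinsic spin connection form and commutes with $\nu$. Since $\bar\nabla\one=0$,
\[
 D\one=-\frac12\sum_jc(e_j)c(Ae_j)\one=\frac H2\one .
\]

Identify two-vectors with elements of the Clifford algebra, and let $\Rm$ be the
curvature operator of $N$. By \eqref{eq:connection}, the Lichnerowicz formula
\cite[Chapter~II, \S8]{LM} reads
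\[
 D^2=\nabla^*\nabla+\frac14\operatorname{Scal}_M+T_{\Rm},\qquad
 T_{\Rm}\Phi:=\frac12\sum_{j<k\leq n}e_je_k\,\Phi\,\Rm(e_je_k).
\]
Let $\tr_M\Rm$ be the trace of $\Rm$ over $\Lambda^2TM$. Then
$\tr\Rm=\tr_M\Rm+\Ric_N(\nu,\nu)$, and the Gauss equation gives
$\operatorname{Scal}_M=2\tr_M\Rm+H^2-|A|^2$.

Write $\Rm':=\Rm+\kappa\operatorname{Id}=\sum_\alpha\omega_\alpha\otimes\omega_\alpha$,
which is possible since $\Rm'\geq0$. Let $\omega_\alpha^\top$ be the projection of
$\omega_\alpha$ to $\Lambda^2TM$. The first Bianchi identity gives, in the Clifford
algebra,
\[
 \sum_\alpha\omega_\alpha^2=-\tr\Rm',\qquad
 \sum_\alpha(\omega_\alpha^\top)^2=-\tr_M\Rm' .
\]
Left and right multiplication by a two-vector are skew-adjoint. Hence
\[
\begin{aligned}
 \langle T_{\Rm'}\Phi,\Phi\rangle
 &=-\frac12\sum_\alpha\langle\Phi\omega_\alpha,\omega_\alpha^\top\Phi\rangle
 \geq-\frac14\sum_\alpha\bigl(|\Phi\omega_\alpha|^2+|\omega_\alpha^\top\Phi|^2\bigr)\\
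 &=-\frac14\bigl(2\tr_M\Rm+\Ric_N(\nu,\nu)+n^2\kappa\bigr)|\Phi|^2 .
\end{aligned}
\]
Finally, $T_{\Rm}=T_{\Rm'}-\kappa T_{\operatorname{Id}}$, and
$T_{\operatorname{Id}}$ has norm at most $n(n-1)/4$. Adding these bounds and
integrating proves \eqref{eq:lichnerowicz}.
\end{proof}

\begin{remark}
Only the conclusions of Lemma~\ref{lem:dirac} are used below. They also hold, with
$\kappa=0$, if $N$ is a spin manifold with a unit parallel spinor $\one$ and $E$ is
the pullback of its spinor bundle. Indeed, $N$ is then Ricci-flat and the term
$T_{\Rm}$ is absent. So Theorems~\ref{thm:main} and~\ref{thm:delta} hold with
$\kappa=0$ in Calabi--Yau, $G_2$ and $\operatorname{Spin}(7)$ manifolds.
\end{remark}

\section{A weighted spinor inequality}\label{sec:inequality}

\subsection{Elementary algebra}
For $a,b,m\in\R^n$ and $t\in\R$, set $\mu:=2(n-3)/(n-1)$ and
\begin{equation}\label{eq:form}
\begin{aligned}
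 \mathcal I(a,b,m,t):={}&\frac n{n-1}\Bigl|a+\frac{m-b}n\Bigr|^2
 -\frac{n-1}n\bigl(|b|^2+t^2-2\langle m,b\rangle\bigr)\\
 &+\mu\bigl(t^2-\langle m,b\rangle\bigr).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:algebra}
If $n\geq6$ and $|m|\leq t$, then
\[
 \mathcal I(a,-a,m,t)\geq\frac4{n-1}|a|^2+\frac{t^2}5,\qquad
 \mathcal I(a,0,m,t)\geq\frac5{n-1}|a|^2+\frac{t^2}5 .
\]
\end{lemma}
\begin{proof}
For $b=-a$, the coefficient of $\langle a,m\rangle$ is
$\frac{2(n+1)}{n(n-1)}-\frac{2(n-1)}n+\mu=0$. Expanding the remaining terms gives
\[
 \mathcal I(a,-a,m,t)=\frac4{n-1}|a|^2+\frac{|m|^2+(n^2-4n-1)t^2}{n(n-1)} .
\]
For $b=0$, we use $(n-5)|a|^2+2\langle a,m\rangle\geq-|m|^2/(n-5)$ and
$\frac1n-\frac1{n-5}\geq-\frac5n$ to obtain
\[
\begin{aligned}
 \mathcal I(a,0,m,t)
 &=\frac{n|a|^2+2\langle a,m\rangle+|m|^2/n}{n-1}+\frac{n^2-4n-1}{n(n-1)}t^2\\
 &\geq\frac5{n-1}|a|^2+\frac{n^2-4n-6}{n(n-1)}t^2 .
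\end{aligned}
\]
Both claims follow, since $5(n^2-4n-6)-n(n-1)=(n-6)(4n+5)\geq0$.
\end{proof}

\subsection{The integral inequality}
Let $\Phi$ be a compactly supported Lipschitz spinor, $h$ a real Lipschitz
function, and $Y$ a measurable vector field that is bounded on $\supp\Phi$. Define
\begin{equation}\label{eq:Xi}
 v:=|\Phi|,\qquad \Xi:=D\Phi-\frac H2\Phi-ih\Phi-c(Y)\Phi .
\end{equation}
We call a bounded measurable function $q\geq0$ an \emph{error function} for
$(\Phi,Y)$ if $\supp\Phi$ is the disjoint union of measurable sets
$\Omega_1,\Omega_2$ such that, almost everywhere,
\begin{equation}\label{eq:error}
 |\nabla v+vY|\leq q\quad\text{on }\Omega_1,\qquad
 |vY|\leq q\quad\text{on }\Omega_2 .
\end{equation}

\begin{remark}
Suppose that $(D-\frac H2-ih)\Psi=0$. The spinor $\Phi=|\Psi|^{-1/2}\Psi$ satisfies
$\Xi=0$ with $Y=-\nabla\log v$, and $v^2=|\Psi|$. The spinor $\Phi=\Psi$ satisfies
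$\Xi=0$ with $Y=0$, and $v^2=|\Psi|^2$. So $\Omega_1$ is the region where we
estimate in $L^1$, and $\Omega_2$ is the region where we estimate in $L^2$.
\end{remark}

\begin{proposition}\label{prop:inequality}
If $q$ is an error function for $(\Phi,Y)$, then, with $C=C(n)$,
\begin{equation}\label{eq:inequality}
\begin{aligned}
 &\frac4{n-1}\int|\nabla v|^2-\frac14\int Wv^2
 +\frac1{n-1}\int_{\Omega_2}|\nabla v|^2
 +\int\Bigl(\frac{h^2}5+\frac{H^2}{4n}\Bigr)v^2\\
 &\quad\leq C\int(\kappa+|\nabla h|)v^2
 +C\int(q+|\Xi|)\bigl(|\nabla v|+|h|v+|H|v+q+|\Xi|\bigr).
\end{aligned}
\end{equation}
\end{proposition}
\begin{proof}
\textbf{Step 1. The twistor form of the Lichnerowicz formula.}
Put
\[
 P_j:=\nabla_{e_j}\Phi+\frac1nc(e_j)D\Phi,\qquad
 \Theta:=D\Phi-\frac H2\Phi=c(Y)\Phi+ih\Phi+\Xi .
\]
Then $\sum_jc(e_j)P_j=0$ and $|P|^2=|\nabla\Phi|^2-\frac1n|D\Phi|^2$. Since $c(Y)$
and $i$ are skew-adjoint,
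$|D\Phi|^2=\frac14H^2v^2+H\langle\Xi,\Phi\rangle+|\Theta|^2$.
Substituting into \eqref{eq:lichnerowicz} gives
\begin{equation}\label{eq:twistor}
 \int\Bigl(|P|^2-\frac{n-1}n|\Theta|^2\Bigr)
 \leq\int\Bigl(\frac W4-\frac{H^2}{4n}+\frac{n^2\kappa}2\Bigr)v^2+\int|H||\Xi|v .
\end{equation}

\medskip
\noindent\textbf{Step 2. Pointwise estimates.}
Define the current $J$ by $\langle J,X\rangle:=\langle ic(X)\Phi,\Phi\rangle$.
It satisfies $|J|\leq v^2$. Where $v>0$, set
\[
 a:=\nabla v,\qquad b:=vY,\qquad m:=hJ/v,\qquad t:=|h|v,
\]
so that $|m|\leq t$. On $\{v=0\}$ we have $\nabla\Phi=0$ almost everywhere, and we
set these four quantities equal to zero.

For any orthonormal frame,
$|P_1|^2=|\sum_{j\geq2}c(e_j)P_j|^2\leq(n-1)\sum_{j\geq2}|P_j|^2$, and hence
$|P|^2\geq\frac n{n-1}|P_1|^2$. Take $e_1$ in the direction of the vector with
components $\langle P_j,\Phi\rangle/v$. Since
$\langle c(e_j)c(Y)\Phi,\Phi\rangle=-Y_jv^2$, these components are
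\[
 \frac{\langle P_j,\Phi\rangle}v
 =a_j+\frac{m_j-b_j}n+\frac{\langle c(e_j)\Xi,\Phi\rangle}{nv}.
\]
The last terms form a vector of length at most $|\Xi|$. Moreover,
\[
 |c(Y)\Phi+ih\Phi|^2=|b|^2+t^2-2\langle m,b\rangle .
\]
Comparing with \eqref{eq:form}, we find that
\begin{equation}\label{eq:pointwise}
\begin{aligned}
 |P|^2-\frac{n-1}n|\Theta|^2
 \geq{}&\mathcal I(a,b,m,t)-\mu\bigl(t^2-\langle m,b\rangle\bigr)\\
 &-C|\Xi|\bigl(|a|+|b|+t+|\Xi|\bigr).
\end{aligned}
\end{equation}

\medskip
\noindent\textbf{Step 3. The divergence of the current.}
The operators $ic(e_j)$ are self-adjoint, so
\[
 \dv J=2\langle iD\Phi,\Phi\rangle
 =2\langle J,Y\rangle-2hv^2+2\langle i\Xi,\Phi\rangle .
\]
Multiplying by $h/2$ and integrating by parts gives
\begin{equation}\label{eq:current}
 \int\bigl(t^2-\langle m,b\rangle\bigr)
 =\int\Bigl(\frac12\langle\nabla h,J\rangle+h\langle i\Xi,\Phi\rangle\Bigr)
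 \leq\int\Bigl(\frac12|\nabla h|v^2+t|\Xi|\Bigr).
\end{equation}

\medskip
\noindent\textbf{Step 4. Conclusion.}
By \eqref{eq:error}, the vector $b$ is within $q$ of $-a$ on $\Omega_1$ and within
$q$ of $0$ on $\Omega_2$. In particular $|b|\leq|a|+q$. Since $\mathcal I$ is a
quadratic form, replacing $b$ by $-a$ on $\Omega_1$, or by $0$ on $\Omega_2$,
changes it by at most $Cq(|a|+t+q)$. Now integrate \eqref{eq:pointwise} and apply
Lemma~\ref{lem:algebra}, \eqref{eq:twistor} and \eqref{eq:current}.
\end{proof}

\begin{corollary}\label{cor:coercive}
Let $\delta>(n-1)/16$. There are $C_0\geq1$ and $\varepsilon>0$, depending only on
$n$ and $\delta$ and satisfying $16C_0\varepsilon^2\leq1$, with the following
property. Suppose that $\Omega$ is $\delta$-stable, $\lambda_1(\Omega)\geq1$,
$\kappa\leq\varepsilon$, and $|\nabla h|\leq\varepsilon(1+h^2)$. If
$\supp\Phi\subset\Omega$ and $q$ is an error function for $(\Phi,Y)$, then
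\begin{equation}\label{eq:coercive}
 \int(1+h^2)|\Phi|^2\leq C_0\int\bigl(q^2+|\Xi|^2\bigr).
\end{equation}
\end{corollary}
\begin{proof}
By $\delta$-stability, the first two terms of \eqref{eq:inequality} add up to at
least $(\frac4{n-1}-\frac1{4\delta})\int|\nabla v|^2$, and this coefficient is
positive. Use Young's inequality to absorb $|\nabla v|$, $|h|v$ and $|H|v$ from the
right-hand side. Since $\int v^2\leq\int|\nabla v|^2$, we obtain
\[
 \int(1+h^2)v^2\leq C_1\int\bigl((\kappa+|\nabla h|)v^2+q^2+|\Xi|^2\bigr)
\]
with $C_1=C_1(n,\delta)\geq1$. Also $\kappa+|\nabla h|\leq2\varepsilon(1+h^2)$.
Take $C_0:=2C_1$ and $\varepsilon:=1/(8C_1)$.
\end{proof}

\section{Integrability of the Green spinor}\label{sec:green}

Fix $C_0$ and $\varepsilon$ as in Corollary~\ref{cor:coercive}, and fix
$L=L(n,\delta)$ such that
\begin{equation}\label{eq:L}
 L\geq\frac\pi\varepsilon+4,\qquad 24C_0e^{-\varepsilon L}<1 .
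\end{equation}
In this section $\Omega=B_r(p)$ is a $\delta$-stable ball with compact closure,
$\kappa\leq\varepsilon$, and $r$ and $\varphi$ are as in
Lemma~\ref{lem:reduction}.

\subsection{Construction}
Put
\[
 s:=d(p,\cdot)-(r-L),\qquad \Gamma:=\{L-2\leq s\leq L-1\}.
\]
Thus $\Omega=\{s<L\}$ and $\supp\varphi\subset\{s<0\}$. For $T\geq1$, define
\[
 h_T:=\begin{cases}
 0,&s\leq L/2,\\
 \min\{\tan(\varepsilon(s-L/2)),T\},&L/2<s<L/2+\pi/(2\varepsilon),\\
 T,&s\geq L/2+\pi/(2\varepsilon).
 \end{cases}
\]
This function is Lipschitz and satisfies $|\nabla h_T|\leq\varepsilon(1+h_T^2)$.
By \eqref{eq:L}, it equals $T$ on $\Gamma$.

\begin{lemma}\label{lem:existence}
For every $T\geq1$ there is a $C^1$ spinor $\Psi_T$ on $\Omega$ with
\begin{equation}\label{eq:green}
 \Bigl(D-\frac H2-ih_T\Bigr)\Psi_T=\varphi^2\one,
\end{equation}
such that $\int_\Gamma|\Psi_T|\to0$ as $T\to\infty$.
\end{lemma}
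\begin{proof}
Apply \eqref{eq:coercive} with $h=-h_T$, $Y=0$ and $q=0$. For every smooth $\Phi$
with compact support in $\Omega$, it gives
\[
 \|\Phi\|_{L^2}^2\leq C_0\Bigl\|\Bigl(D-\frac H2+ih_T\Bigr)\Phi\Bigr\|_{L^2}^2 .
\]
Hence $(D-\frac H2+ih_T)\Phi\mapsto\int\langle\Phi,\varphi^2\one\rangle$ is a
well-defined bounded functional on a subspace of $L^2$. The Riesz representation
theorem yields a weak solution of \eqref{eq:green} with
$\int_\Omega|\Psi_T|^2\leq C_0\int\varphi^4$. Since $D$ is elliptic and $h_T$ is
Lipschitz, the Calder\'on--Zygmund estimates show that $\Psi_T$ is $C^1$.

Choose a Lipschitz function $0\leq\eta\leq1$, independent of $T$, that has compact
support in $\Omega$ and equals $1$ on $\{s\leq L-1\}$. Apply \eqref{eq:coercive} to
$\Phi=\eta\Psi_T$ with $h=h_T$, $Y=0$ and $q=0$. Then
$\Xi=\varphi^2\one+c(\nabla\eta)\Psi_T$ is bounded in $L^2$ independently of $T$.
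Thus $T^2\int_\Gamma|\Psi_T|^2$ is bounded. The set $\Gamma$ has finite volume, so
the Cauchy--Schwarz inequality completes the proof.
\end{proof}

The rate of this convergence depends on the geometry of $\Omega$. This does no harm,
because we will let $T\to\infty$ with $\Omega$ fixed.

\subsection{The $L^1$ estimate}
Define
\[
 w:=e^{\varepsilon\max\{s,0\}},\qquad \zeta:=\min\{1,\max\{L-1-s,0\}\}.
\]
Then $\zeta$ has compact support in $\Omega$, $|\nabla\zeta|\leq1$, and
$\nabla\zeta=0$ outside $\Gamma$. On $\supp\varphi$ we have $\zeta=w=1$.

\begin{proposition}\label{prop:L1}
For every $T\geq1$,
\begin{equation}\label{eq:L1}
 \int_{\{s\geq0\}}(1+h_T^2)\zeta^2w^2|\Psi_T|
 \leq24C_0+16C_0e^{2\varepsilon L}\int_\Gamma|\Psi_T| .
\end{equation}
\end{proposition}
\begin{proof}
\textbf{Step 1. The test spinor.}
Write $\Psi=\Psi_T$ and $h=h_T$. For $\tau>0$, put
\[
 U:=\max\{|\Psi|,\varphi^2+\tau\},\qquad
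 \Phi:=\zeta wU^{-1/2}\Psi,\qquad Y:=-\frac12\nabla\log U .
\]
The spinor $\Phi$ is Lipschitz with compact support in $\Omega$, and
$v=\zeta wU^{-1/2}|\Psi|$. By \eqref{eq:Xi} and \eqref{eq:green},
\[
 \Xi=U^{-1/2}\varphi^2\one+U^{-1/2}c(\nabla(\zeta w))\Psi .
\]
Set $\rho:=U^{-1/2}|\Psi||\nabla(\zeta w)|$. Since $U\geq\varphi^2$ and
$U\geq|\Psi|$,
\begin{equation}\label{eq:rho}
 |\Xi|\leq|\varphi|+\rho,\qquad
 \rho\leq\varepsilon v+w|\nabla\zeta||\Psi|^{1/2}.
\end{equation}

\medskip
\noindent\textbf{Step 2. The error function.}
Let $\Omega_1$ be the part of $\supp\Phi$ where $|\Psi|>\varphi^2+\tau$, and let
$\Omega_2$ be the rest. On $\Omega_1$ we have $U=|\Psi|$ and $v=\zeta wU^{1/2}$, so
\[
 |\nabla v+vY|=U^{1/2}|\nabla(\zeta w)|=\rho .
\]
On $\Omega_2$ we have $\nabla U=2\varphi\nabla\varphi$ almost everywhere. Using
$v\leq\zeta wU^{1/2}$ and $|\varphi|\leq U^{1/2}$, we get
\[
 |vY|=\frac{v|\varphi||\nabla\varphi|}U\leq\zeta w|\nabla\varphi|=|\nabla\varphi| .
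\]
Thus $q:=\rho+|\nabla\varphi|$ is an error function for $(\Phi,Y)$.

\medskip
\noindent\textbf{Step 3. Absorption.}
By \eqref{eq:rho},
\[
 q^2+|\Xi|^2\leq8\varepsilon^2v^2+8w^2|\nabla\zeta|^2|\Psi|
 +2|\nabla\varphi|^2+2\varphi^2 .
\]
Insert this into \eqref{eq:coercive}. Since $8C_0\varepsilon^2\leq1/2$, the first
term can be absorbed, and \eqref{eq:normalization} gives
\[
 \int(1+h^2)v^2\leq2C_0\Bigl(12+8e^{2\varepsilon L}\int_\Gamma|\Psi|\Bigr).
\]
On $\{s\geq0\}$ we have $\varphi=0$, so $v^2$ increases to $\zeta^2w^2|\Psi|$ as
$\tau\downarrow0$. Monotone convergence proves \eqref{eq:L1}.
\end{proof}

\section{The flux and the eigenvalue estimate}\label{sec:flux}

\subsection{The flux identity}
\begin{proof}[Proof of Theorems~\ref{thm:delta} and~\ref{thm:main}]
With $\varepsilon$ and $L$ as in Section~\ref{sec:green}, we show that
\[
 \lambda_1(B_R(p))\leq\max\{16L^2R^{-2},\kappa/\varepsilon\}.
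\]
If this fails, Lemma~\ref{lem:reduction} puts us in the situation of
Section~\ref{sec:green}. Pair \eqref{eq:green} with $\zeta^2\one$ and integrate by
parts. Since $D\one=\frac H2\one$, we obtain
\[
\begin{aligned}
 1=\int\varphi^2
 &=\int\bigl\langle\Psi_T,\ ih_T\zeta^2\one+2\zeta c(\nabla\zeta)\one\bigr\rangle\\
 &\leq\int h_T\zeta^2|\Psi_T|+2\int_\Gamma|\Psi_T| .
\end{aligned}
\]
Where $h_T\neq0$, we have $s\geq L/2$, and hence
$h_T\leq e^{-\varepsilon L}(1+h_T^2)w^2$. Proposition~\ref{prop:L1} now gives
\[
 1\leq24C_0e^{-\varepsilon L}
 +\bigl(16C_0e^{\varepsilon L}+2\bigr)\int_\Gamma|\Psi_T| .
\]
Let $T\to\infty$ and use Lemma~\ref{lem:existence}. The resulting inequality
$1\leq24C_0e^{-\varepsilon L}$ contradicts \eqref{eq:L}. This proves
Theorem~\ref{thm:delta}. For $n\leq16$ the value $\delta=1$ is admissible, and
Theorem~\ref{thm:main} follows.
\end{proof}

\subsection{Geometric consequences}
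\begin{proof}[Proof of Corollary~\ref{cor:minimal}]
Theorem~\ref{thm:main} provides a nonzero $f\in C_c^\infty(B_R(p))$ with
$\|\nabla f\|_{L^2}\leq CR^{-1}\|f\|_{L^2}$. Then
$\int|\nabla(f^2)|\leq2CR^{-1}\int f^2$. By the coarea formula and Sard's theorem,
some regular superlevel set of $f^2$ satisfies~(1). Inserting $f$ into
\eqref{eq:stability} gives~(2).

For~(3), let $\pi$ be the projection, let $d$ be the diameter of
$\pi F(B_R(p))$, and put $u:=|\pi F-\pi F(p)|^2$. Minimality gives
$\Delta u=2(2-|\pi\nu|^2)\geq2$, and $|\nabla u|\leq2d$ on $B_R(p)$. Therefore
\[
 2\int f^2\leq-2\int f\langle\nabla f,\nabla u\rangle\leq\frac{4Cd}R\int f^2,
\]
which proves~(3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:radius}]
Since $|A|^2\geq H^2/n$, a stable ball $B_R(p)$ with compact closure satisfies
\[
 \frac{H^2}n+\inf\Ric_N\leq\lambda_1(B_R(p))\leq C(R^{-2}+\kappa).
\]
For $\kappa=0$ this is the radius bound. For $\kappa>0$, use $\Ric_N\geq-n\kappa$
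and absorb the multiples of $\kappa$ into $H^2/n$.

Now let $M$ be complete with index $I$, and take a minimizing geodesic of length
$\ell$. There are $I+1$ disjoint balls of radius $\ell/(2I+2)$ centered on it. One
of them is stable, since otherwise the index would be at least $I+1$. The radius
bound gives $\ell\leq C(I+1)\Lambda^{-1/2}$. So $M$ is bounded, and hence compact.
\end{proof}

\section{The critical dimension}\label{sec:critical}

When $n=17$, the first two terms of \eqref{eq:inequality} are only known to have a
nonnegative sum. If $H\neq0$, the term $H^2v^2/(4n)$ still gives a global $L^1$
estimate.

\begin{proof}[Proof of Theorem~\ref{thm:docarmo}]
By Corollary~\ref{cor:radius} we may assume that $n=17$. Suppose that $H\neq0$.
There is a compact set $K$ such that $M\setminus K$ is stable, since otherwise we
could find arbitrarily many disjointly supported functions violating
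\eqref{eq:stability}. We apply Proposition~\ref{prop:inequality} with $h=0$ and
$\kappa=0$. For spinors supported in $M\setminus K$, stability gives
\begin{equation}\label{eq:critical}
 \int_{\Omega_2}|\nabla v|^2+\int v^2
 \leq C\int(q+|\Xi|)\bigl(|\nabla v|+v+q+|\Xi|\bigr),
\end{equation}
where $C$ may now depend on $H$. Fix $o\in M$ and Lipschitz functions
$0\leq\zeta_j\leq1$ that equal $1$ on $B_j(o)$, vanish outside $B_{2j}(o)$, and
satisfy $|\nabla\zeta_j|\leq1/j$.

\medskip
\noindent\textbf{Step 1. The Green spinor.}
Taking $Y=0$, $q=0$ and $\Omega_2=\supp\Phi$ in \eqref{eq:critical} gives
\begin{equation}\label{eq:critical-L2}
 \int\bigl(|\nabla|\Phi||^2+|\Phi|^2\bigr)
 \leq C\int\Bigl|\Bigl(D-\frac H2\Bigr)\Phi\Bigr|^2 .
\end{equation}
Fix a smooth function $\vartheta$ that vanishes near $K$ and equals $1$ outside a
compact set $K'$. Let $\varphi\in C_c^\infty(M\setminus K')$ with
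$0\leq\varphi\leq1$. As in Lemma~\ref{lem:existence}, \eqref{eq:critical-L2}
produces a smooth spinor $\Psi$ on $M\setminus K$ with
\begin{equation}\label{eq:critical-green}
 \Bigl(D-\frac H2\Bigr)\Psi=\varphi\one,\qquad
 \int_{M\setminus K}|\Psi|^2\leq C\int\varphi,
\end{equation}
where $C$ is independent of $\varphi$.

\medskip
\noindent\textbf{Step 2. Integrability at infinity.}
Put $u:=|\Psi|$. Let $\eta\geq0$ be smooth, zero near $K\cup\supp\varphi$, and equal
to $1$ outside a compact set. Applying \eqref{eq:critical-L2} to $\eta\zeta_j\Psi$
and letting $j\to\infty$ shows that $\nabla(\eta u)\in L^2$.

For $\tau>0$, set $U:=\max\{u,\tau\}$ and $G:=uU^{-1/2}$. Almost everywhere,
\begin{equation}\label{eq:G}
 G^2\leq u,\qquad G|\nabla G|\leq|\nabla u|,\qquad
 G^2+|\nabla G|^2\leq\tau^{-1}\bigl(u^2+|\nabla u|^2\bigr).
\end{equation}
Take $\Phi=\eta\zeta_jU^{-1/2}\Psi$ and $Y=-\frac12\nabla\log U$. Then
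$v=\eta\zeta_jG$ and $|\Xi|=G|\nabla(\eta\zeta_j)|$. As in the proof of
Proposition~\ref{prop:L1}, $q:=|\Xi|$ is an error function, with $\Omega_1$ the
part of $\supp\Phi$ where $u>\tau$. For large $j$, \eqref{eq:critical} gives
\[
 \int\eta^2\zeta_j^2G^2
 \leq C_\eta\int_{\supp\nabla\eta}\bigl(G^2+G|\nabla G|\bigr)
 +\frac Cj\int_{M\setminus B_j(o)}\bigl(G^2+|\nabla G|^2\bigr).
\]
By \eqref{eq:G}, the last term tends to zero as $j\to\infty$ with $\tau$ fixed, and
the first term on the right is bounded independently of $\tau$. Letting
$j\to\infty$ and then $\tau\downarrow0$, we conclude that
$\int\eta^2|\Psi|<\infty$.

\medskip
\noindent\textbf{Step 3. The flux.}
Pair the equation in \eqref{eq:critical-green} with $\vartheta\zeta_j\one$. For
large $j$,
\[
 \int\varphi=\int\langle\Psi,c(\nabla\vartheta)\one\rangle
 +\int\langle\Psi,c(\nabla\zeta_j)\one\rangle .
\]
The last integral tends to zero by Step~2. By \eqref{eq:critical-green},
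\[
 \int\varphi\leq C\|\nabla\vartheta\|_{L^2}\Bigl(\int\varphi\Bigr)^{1/2}.
\]
Thus $\int\varphi$ is bounded independently of $\varphi$, and $M$ has finite volume.
On the other hand, a complete noncompact submanifold of Euclidean space with bounded
mean curvature has infinite volume~\cite{Fre}. This contradiction shows that $H=0$.
\end{proof}

\end{document}
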